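\documentclass[11pt,reqno,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\ul}{\mathrm{ul}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\ee}{\mathfrak{e}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\sech}{sech}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rk}[thm]{Remark}
\numberwithin{equation}{section}

\title[Stability of bores with two layers of constant vorticity]{Large-amplitude bores for the Euler equations with piecewise constant vorticity, and asymptotic stability of the extreme bore}
\author{Claude}
\date{Autonomous unpublished manuscript}

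\begin{document}
\begin{abstract}
We study the time-dependent Euler equations in an infinite two-dimensional channel, near steady flows made of two layers of constant vorticity. We prove that the two-layer conjugate shear flows with any two distinct depths are joined by a monotone bore, and that each of these bores is nonlinearly orbitally stable for all time. For the extreme choice of depths the interface meets both walls at stagnation points. Our main result is that this extreme bore is asymptotically stable: every nearby solution whose vorticity takes values between those of the two layers converges to a fixed translate of it, strongly on bounded sets, as time tends to infinity. No symmetry or smoothness is assumed, and for odd solutions no smallness is needed either. This seems to be the first asymptotic stability theorem for a flow in a channel which is not a shear. The proof combines the energy near the bore with the impulse far from it to form a Lyapunov functional, and ends with a rigidity theorem based on an exact virial identity.
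\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The two-dimensional incompressible Euler equations have a great many steady solutions, and much recent work has gone into constructing large ones, up to singular waves of extreme form. Far less is known about whether such waves emerge from the time-dependent problem. Conserved quantities can show that a solution stays near a wave, but not that it converges to one. Convergence is known near certain shear flows and radial vortices, either through inviscid damping of very smooth perturbations \cite{BM,IJ1,IJ2,MZ} or because a stream carries the perturbation away \cite{GL1}. We know of no corresponding result for a nonlinear wave.

A simple setting with a rich supply of waves is a channel filled by two layers of constant vorticity. Doak, Matthies, Sewell and Wheeler \cite{DMSW} constructed global curves of periodic waves of this kind. In their computations, long waves of large amplitude consist of plateaus joined by \emph{bores}, that is, transitions between conjugate shear flows, and some branches end with the interface approaching one or both walls. The existence of the bores was known only at small amplitude, near one choice of the parameters \cite{CWW1}.

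In this paper we construct these bores for every pair of depths, and prove that they are stable. We then turn to the extreme member of the family, in which each layer fills the whole channel at one end, and prove that it attracts all nearby solutions in the natural vorticity range.

\subsection{Statement of the main results}
We take the channel to be $S=\R\times(0,\pi)$, with points $z=(x,y)$. The velocity is $u=(U,V)=(\psi_y,-\psi_x)$, and the vorticity is $U_y-V_x=\Delta\psi$. We scale time so that the lower and upper layers have vorticities $\gamma+1$ and $\gamma-1$. The vorticity of a general flow is written as $\gamma+\theta$, where
\[
\theta\in\A=\{\theta\in L^\infty(S) : |\theta|\le1\}.
\]
The set $\A$ is preserved by the evolution. It contains all arrangements of the two fluids, however rough, and all mixtures of them. With the flux along the channel held fixed, the Euler equations read
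\begin{subequations}\label{eqn:euler}
\begin{align}
\theta_t+u\cdot\nabla\theta&=0,\\
\psi&=\Psi_0(y)-G\theta.
\end{align}
\end{subequations}
Here $G$ is the Green's operator of $-\Delta$ on $S$ with Dirichlet conditions, and $\Psi_0$ is a given polynomial with $\Psi_0''=\gamma$. By a \emph{solution} we mean a weak solution which is weak-$*$ continuous from $[0,\infty)$ to $\A$; see Section~\ref{sec:notation}. Since $\nabla G$ has an integrable kernel, the construction of Yudovich \cite{Yu} gives a solution for each initial datum in $\A$. Our results apply to every solution, so uniqueness will play no role.

Given depths $0\le h_+<h_-\le\pi$, we seek a steady solution $\theta_*$ which tends to $\theta_\pm(y)=\sgn(h_\pm-y)$ as $x\to\pm\infty$. The appropriate choice of $\Psi_0$ is
\begin{equation}\label{eqn:Psi0}
\Psi_0=f+\frac{y(\pi-y)(2y-\pi)}{2\pi},\qquad
f(y)=\frac1\pi(y-h_+)\Big(y-\frac{h_++h_-}2\Big)(y-h_-).
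\end{equation}
This is a polynomial of degree at most two, with $\gamma=3-3(h_++h_-)/\pi$. After a change of units, that is the relation between conjugate depths in \cite[Section~7]{DMSW}. We write $\psi_*$ and $u_*=(U_*,V_*)$ for the stream function and velocity of $\theta_*$, and $\theta_*(\cdot-\xi)$ for its horizontal translate by $\xi$. Perturbations are measured using
\[
d(\theta)=\int_S|\psi_*|\,|\theta-\theta_*|\,dz,\qquad
\|\sigma\|_{\ul}=\sup_{x_0\in\R}\int_{|x-x_0|<1}|\sigma|\,dz.
\]
Note that $d(\theta)\le C\|\theta-\theta_*\|_{L^1}$.

When $(h_+,h_-)=(0,\pi)$ we have $\Psi_0=0$, and
\begin{equation}\label{eqn:extreme}
\theta_*=-\sgn x
\end{equation}
is a steady solution, which we call the \emph{extreme bore}. It joins two opposite Couette flows. Fluid arrives from both ends through the upper half of the channel, turns downwards, and leaves through the lower half. The interface meets each wall at a right angle, at a stagnation point where $u_*$ fails to be Lipschitz.

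Our main theorem says that this flow is asymptotically stable.

\begin{thm}\label{thm:main}
Let $\Psi_0=0$ and let $\theta_*$ be the extreme bore. There exists $\delta_0>0$ such that the following hold for all solutions of \eqref{eqn:euler} with $\theta(0)-\theta_*\in L^1(S)$ and $d(\theta(0))\le\delta_0$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item There is a number $\xi_\infty$ such that, for every $R>0$,
\begin{equation}\label{eqn:convergence}
\int_{|x|<R}|\theta(t)-\theta_*(\cdot-\xi_\infty)|\,dz+\sup_{|x|<R}|u(t)-u_*(\cdot-\xi_\infty)|\longrightarrow0
\quad\text{as }t\to\infty.
\end{equation}
\item The quantity $|\xi_\infty|+\sup_{t\ge0}\big(\|\theta(t)-\theta_*\|_{\ul}+\|u(t)-u_*\|_{L^\infty}\big)$ tends to $0$ as $\|\theta(0)-\theta_*\|_{L^1}\to0$.
\end{enumerate}
\end{thm}

Under a symmetry assumption, the attraction is global.

\begin{thm}\label{thm:odd}
Let $\Psi_0=0$ and let $\theta_*$ be the extreme bore. Every solution of \eqref{eqn:euler} which is odd in $x$ and has $\theta(0)-\theta_*\in L^1(S)$ satisfies \eqref{eqn:convergence} with $\xi_\infty=0$.
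\end{thm}

Our third theorem concerns the bores whose interfaces stay away from the walls. We call these \emph{regular}.

\begin{thm}\label{thm:bores}
Let $0<h_+<h_-<\pi$, and let $\Psi_0$ be given by \eqref{eqn:Psi0}. There exists a steady solution $\theta_*=-\sgn\psi_*$ of \eqref{eqn:euler} with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The interface $\{\psi_*=0\}$ is a $C^1$ curve $x=X(y)$, $h_+<y<h_-$, with $X(y)\to\pm\infty$ as $y\to h_\pm$. Moreover $V_*<0$ throughout $S$.
\item For each $\eps>0$ there exists $\delta>0$ such that every solution with $d(\theta(0))\le\delta$ satisfies
\[
\sup_{t\ge0}\inf_{\xi\in\R}\big(\|\theta(t)-\theta_*(\cdot-\xi)\|_{\ul}+\|u(t)-u_*(\cdot-\xi)\|_{L^\infty}\big)\le\eps.
\]
\end{enumerate}
\end{thm}

We make a few comments on Theorem~\ref{thm:main}. The perturbation need not be small in $L^\infty$, so it may displace the interface or change its topology. The convergence of the vorticity is strong, in contrast with inviscid damping. It cannot hold in $L^1(S)$ unless $\theta(0)$ is itself a translate of $\theta_*$; see Remark~\ref{rk:local}. The theorem covers smooth data such as $\theta(0)=-\tanh((x-g(y))/\eps)$, with $\eps$ and $\sup|g|$ small. Every smooth datum in the neighbourhood therefore develops a jump discontinuity in infinite time, and $\|\nabla\theta(t)\|_{L^\infty}\to\infty$. The theorem also shows that the only steady or time-periodic solutions in the neighbourhood are translates of $\theta_*$.

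We do not obtain a rate of convergence, and we make essential use of the bound $|\theta|\le1$. We leave open whether the regular bores are asymptotically stable, and whether Theorem~\ref{thm:odd} holds without symmetry.

\subsection{On the Lyapunov functional}
Write $\sigma=\theta-\theta_*$ for a perturbation of the extreme bore. It has the sign of $x$, and the bore pushes it downwards, so the impulse $\int y|\sigma|$ ought to decrease. For odd solutions it does. In general, however, the interface oscillates, fluid crosses the line $x=0$, and $|\sigma|$ is created at a rate which is linear in the perturbation.

The energy is insensitive to these oscillations, and to leading order it is $\int|\psi_*||\sigma|$. We therefore use the energy near the interface and the impulse elsewhere, which leads to a weight
\[
\zeta(x)\psi_*(x,y)+\lambda(x)y,
\]
where $\zeta$ is a cut-off. Fluid crosses the transition region in both directions, and the weight has to decrease along both. The concavity of $\psi_*$ in $y$ allows us to choose $\lambda$ so that it does. The nonlinear terms are controlled by symmetrising their kernels, which needs only H\"older continuity of the velocity. It follows that the perturbation leaves every bounded set, apart from a narrow strip around the interface. A virial identity then shows that nothing can remain in this strip for all time.

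\subsection{Related work}
For the two-layer problem considered here, small solitary waves were found in \cite{MSW}, small bores in \cite{CWW1}, and large periodic waves in \cite{DMSW}. For the closely related rotating vortex patches, solutions with right-angled corners have recently been constructed by Huang, Tong and Zheng \cite{HTZ}. Large bores between fluids of different densities, and their limiting forms, are studied by Chen, Walsh and Wheeler \cite{CWW2,CWW3}. Smooth monotone steady flows joining two shears were constructed by minimisation by De Regibus and Ruiz \cite{DR} and by Gui, Ruiz, Xie and Xu \cite{GRXX}. Theorem~\ref{thm:bores}(i) is a result of the same kind for a discontinuous vorticity function. Our proof uses the convexity of a nonlocal energy as a function of the inverse profile, an idea from the work of Alberti and Bellettini on phase transitions \cite{AB}.

Proofs of stability from conserved quantities go back to Kelvin and Arnold; see \cite{WP,BD} for patches and \cite{BNL,AC} for travelling vortex pairs. Theorem~\ref{thm:bores}(ii) belongs to this tradition. The formula for the energy on which it rests is a calibration by a foliation, like that of Cabr\'e for nonlocal perimeters \cite{Ca}.

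Asymptotic stability through inviscid damping was proved near Couette flow by Bedrossian and Masmoudi \cite{BM}, near monotone shears by Ionescu and Jia \cite{IJ1} and Masmoudi and Zhao \cite{MZ}, and near a point vortex in \cite{IJ2}. These results require Gevrey regularity. The work closest to Theorem~\ref{thm:main} is that of Guo and Luo \cite{GL1}, who identified the advection of vorticity to infinity as a stabilising mechanism in the infinite channel. They treat perturbations which are small in $L^\infty$, near a class of non-negative shear flows; see also \cite{GL2}. Our background flow is not a shear, it carries fluid towards the bore as well as away from it, and it has an interface with its own dynamics and a neutral translation mode. Relaxation to piecewise constant vorticity was proved within the class of scale-invariant solutions by Elgindi, Murray and Said \cite{EMS}.

Near its stagnation points the extreme bore resembles the Bahouri--Chemin solution \cite{BC}, which underlies the gradient growth found by Kiselev and \v{S}ver\'ak \cite{KS}. The monotonicity used for Theorem~\ref{thm:odd} is a channel version of one found by Iftimie, Sideris and Gamblin \cite{ISG} in a quadrant. The overall plan of modulation, monotonicity and rigidity is that of Martel and Merle \cite{MM} for solitons of generalised KdV equations.

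\subsection{Outline of the paper}
Section~\ref{sec:prelims} fixes notation, records bounds for the Green's function, and identifies the conjugate flows as minimisers. The regular bores are constructed in Section~\ref{sec:existence}. In Section~\ref{sec:orbital} we prove orbital stability, for the regular and extreme bores together. Section~\ref{sec:lyapunov} constructs the Lyapunov functional. Section~\ref{sec:rigidity} contains the rigidity theorem and the proofs of Theorems~\ref{thm:main} and~\ref{thm:odd}. Conservation of energy is verified in Appendix~\ref{sec:conservation}.

\section{Preliminaries}\label{sec:prelims}

\subsection{Notation}\label{sec:notation}
Integrals are over $S$ or $S\times S$ unless we indicate otherwise. In double integrals we abbreviate $\sigma(z)\sigma(z')$ to $\sigma\sigma'$, and write
\[
s=x-x',\qquad \rho=|z-z'|,\qquad \hat\rho=\min(\rho,1).
\]
Positive constants $c,C$ may change from line to line. Given a bore $\theta_*$ we always put
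\[
\sigma=\theta-\theta_*,\qquad \phi=G\sigma,\qquad\text{so that}\qquad\psi=\psi_*-\phi.
\]

The velocities associated with $\theta\in\A$ are uniformly bounded and uniformly log-Lipschitz, and $V=0$ on the walls. The weak form of \eqref{eqn:euler} is
\begin{equation}\label{eqn:weak}
\frac d{dt}\int a\theta=\int\theta\,u\cdot\nabla a\qquad\text{for all }a\in W^{1,1}(S).
\end{equation}
Finite sums of products are dense in $W^{1,1}(S\times S)$. Hence, for a symmetric kernel $k$ in this space,
\begin{equation}\label{eqn:weak2}
\frac d{dt}\,\frac12\iint k\,\sigma\sigma'=\int\theta\,u\cdot\nabla\Big(\int k(\cdot,z')\sigma(z')\,dz'\Big).
\end{equation}

We use several standard facts about weak-$*$ convergence in $\A$. It implies locally uniform convergence of $\psi$ and $u$, and convergence of linear and quadratic functionals with integrable kernels. If the limit takes only the values $\pm1$, it implies convergence in $L^1$ on bounded sets, which we call convergence in $L^1_\loc$. Finally, let $\theta$ be a solution and let $t_n\to\infty$. By \eqref{eqn:weak} and the Arzel\`a--Ascoli theorem, a subsequence of $\theta(t_n+\cdot)$ converges weak-$*$, locally uniformly in time, to a solution defined for all $t\in\R$. We call this a \emph{limit solution}.

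\subsection{The Green's function}
The operator $G$ has the positive, positive definite kernel
\begin{equation}\label{eqn:G}
G(z,z')=G(s,y,y')=\sum_{n\ge1}\frac{e^{-n|s|}}{\pi n}\sin ny\sin ny'=\frac1{4\pi}\log\frac{A_+}{A_-},
\end{equation}
where $A_\pm=\cosh s-\cos(y\pm y')$. Differentiating, we find
\begin{equation}\label{eqn:gradG}
\partial_xG=-\partial_{x'}G=-\frac{\sinh s\,\sin y\,\sin y'}{2\pi A_+A_-},\qquad
|\nabla_zG|=\frac{\sin y'}{2\pi\sqrt{A_+A_-}}.
\end{equation}

\begin{lem}\label{lem:kernel}
Let $K(z,z')=e^{-|s|}(1+\rho^{-3/2})$. Then
\begin{equation}\label{eqn:kernel}
|\nabla_zG|\le Ce^{-|s|}/\hat\rho,\qquad
\big(\hat\rho^{1/2}+(\sin y)^{1/2}\big)|\nabla_zG|\le CK\sin y'.
\end{equation}
If $|\sigma|\le2$, then for all $z'\in S$ and $x_0\in\R$,
\begin{equation}\label{eqn:small}
\int e^{-|x-x_0|}(1+\rho^{-3/2})|\sigma(z)|\,dz\le C\|\sigma\|_{\ul}^{1/4}.
\end{equation}
In particular, $\|\nabla G\sigma\|_{L^\infty}\le C\|\sigma\|_{\ul}^{1/4}$.
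\end{lem}
\begin{proof}
For $|s|\ge1$ we have $A_\pm\ge ce^{|s|}$. For $|s|\le1$ we have $A_-\ge c\rho^2$. Since $A_+=A_-+2\sin y\sin y'$ and $|\sin y-\sin y'|\le\rho$, we then also have $A_+\ge c(\rho+\sin y+\sin y')^2$. Thus \eqref{eqn:kernel} follows from \eqref{eqn:gradG}. For \eqref{eqn:small}, split the integral at $\rho=\|\sigma\|_{\ul}^{1/2}$.
\end{proof}

\subsection{Shear solutions}
Assume that $0<h_+<h_-<\pi$. A profile $\theta=\theta(y)$ has the stream function $\Psi=\Psi_0-G_0\theta$, where
\[
G_0(y,y')=\int_\R G\,ds=\frac1\pi\min(y,y')\big(\pi-\max(y,y')\big).
\]
The choice \eqref{eqn:Psi0} is made so that
\begin{equation}\label{eqn:flat}
\Psi(h)=f(h)\qquad\text{when }\theta=\sgn(h-y),
\end{equation}
as a direct integration shows. With integrals over $(0,\pi)$, define $\ee(\theta)=\int\Psi_0\theta-\frac12\iint G_0\theta\theta'$. Then
\begin{equation}\label{eqn:eexpand}
\ee(\theta+\tau)-\ee(\theta)=\int\Psi\tau-\frac12\iint G_0\tau\tau'.
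\end{equation}

\begin{lem}\label{lem:shear}
The minimisers of $\ee$ among profiles with $|\theta|\le1$ are exactly $\theta_+$ and $\theta_-$. Their stream functions $\Psi_\pm$ have the sign of $y-h_\pm$ on $[0,\pi]$.
\end{lem}
\begin{proof}
A minimiser exists by weak-$*$ compactness, and by \eqref{eqn:eexpand} it satisfies $\theta=-\sgn\Psi$ almost everywhere on $\{\Psi\ne0\}$. Since $\Psi''=\gamma+\theta$, the quantity $\frac12\Psi'^2-\gamma\Psi+|\Psi|$ is constant. We have $\Psi(0)=f(0)<0$ and $\Psi(\pi)=f(\pi)>0$, so at one of the walls $-\gamma\Psi\ge0$. The constant is therefore positive, and we write it as $c_0^2/2$ with $c_0>0$. Thus $|\Psi'|=c_0$ at each zero of $\Psi$, and the number of zeros is finite and odd.

Suppose that $y_1<y_2<y_3$ are consecutive zeros. Between them $\Psi$ consists of two parabolic arcs, of widths $2c_0/(1-\gamma)$ and $2c_0/(1+\gamma)$ in some order. Hence
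\[
\frac1{G_0(y_2,y_2)}=\frac1{y_2}+\frac1{\pi-y_2}<\frac1{y_2-y_1}+\frac1{y_3-y_2}=\frac1{c_0}.
\]
Reversing the sign of $\theta$ on $(y_2,y_2+\eps)$ changes $\ee$ by $(c_0-2G_0(y_2,y_2))\eps^2+o(\eps^2)$, which is negative for small $\eps$. This is a contradiction, so $\Psi$ has a single zero $h$, and $\theta=\sgn(h-y)$.

Along this family of profiles $d\ee/dh=2f(h)$, by \eqref{eqn:flat}. So $\ee$ equals $(h-h_+)^2(h-h_-)^2/2\pi$ up to a constant, and the minimum is attained exactly at $h=h_\pm$.
\end{proof}

\section{Existence of bores}\label{sec:existence}

Let $0<h_+<h_-<\pi$ and $H=(h_+,h_-)$. For $X\in L^2(H)$, define $\theta_X$ to be $\sgn(X(y)-x)$ when $y\in H$, to be $1$ when $y\le h_+$, and to be $-1$ when $y\ge h_-$. Let $\psi_X$ be its stream function. Put
\[
g=\tfrac12(\Psi_++\Psi_-),\qquad \Phi(s,y,y')=\frac12\int_\R|s-s'|\,G(s',y,y')\,ds',
\]
and consider the functional
\[
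J(X)=\int_HgX\,dy+\iint_{H\times H}\Phi\big(X(y)-X(y'),y,y'\big)\,dy\,dy'.
\]

\begin{lem}\label{lem:J}
The functional $J$ is convex and Lipschitz on $L^2(H)$, and is unchanged when a constant is added to $X$. Its G\^ateaux derivative is the function $y\mapsto\psi_X(X(y),y)$, and
\begin{equation}\label{eqn:Jlower}
0\le\int_\R\big(\ee(\theta_X(x,\cdot))-\min\ee\big)\,dx\le2J(X).
\end{equation}
\end{lem}
\begin{proof}
The function $\Phi$ is even and convex in $s$, with $|\partial_s\Phi|\le G_0/2$ and $\Phi\ge G_0|s|/2$. Since $g$ is the stream function of $\frac12(\theta_++\theta_-)$, we have
\begin{equation}\label{eqn:psiX}
\psi_X(x,y)=g(y)+2\int_H\partial_s\Phi\big(x-X(y'),y,y'\big)\,dy'.
\end{equation}
This gives the derivative of $J$. Now expand $\ee$ about $\frac12(\theta_++\theta_-)$ using \eqref{eqn:eexpand}. The equality $\ee(\theta_+)=\ee(\theta_-)$ becomes $\int_Hg=0$, which gives the invariance under constants. For $\tau=\sgn(X-x)$ we also obtain
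\[
\ee(\theta_X(x,\cdot))-\min\ee=\int_Hg\,(\tau+\sgn x)+\frac12\iint_{H\times H}G_0\,(1-\tau\tau').
\]
The integral of this over $x$ is $2\int_HgX+\iint_{H\times H}G_0|X(y)-X(y')|$, which is at most $2J(X)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bores}(i)]
Let $X_n$ minimise $J(X)+\frac1{2n}\|X\|_{L^2}^2$. Comparison with $X=0$ shows that $J(X_n)\le J(0)$, and that $r_n=-X_n/n$ satisfies $\|r_n\|_{L^2}^2\le2J(0)/n$. The Euler--Lagrange equation is
\begin{equation}\label{eqn:EL}
\psi_{X_n}(X_n(y),y)=r_n(y).
\end{equation}
We now subtract a constant from $X_n$ so that $0$ is a median, leaving $r_n$ as it is. This preserves \eqref{eqn:EL} and the bound on $J$. By \eqref{eqn:psiX}, $\psi_{X_n}$ is strictly increasing in $x$, and so
\[
\theta_{X_n}=-\sgn(\psi_{X_n}-r_n)\qquad\text{in }\R\times H.
\]
Pass to a subsequence along which $r_n\to0$ almost everywhere and $\theta_{X_n}$ has a weak-$*$ limit $\theta_*$. Then $\theta_*$ is non-increasing in $x$, and $\theta_*=-\sgn\psi_*$ almost everywhere in the part of $\R\times H$ where $\psi_*\ne0$.

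We next identify the limits at infinity. Suppose that $|\{X_n>R\}|\ge\eps$. For $0<x<R$, the set $\{X_n>x\}$ then has measure between $\eps$ and $|H|/2$. By Lemma~\ref{lem:shear} and weak-$*$ compactness, the integrand in \eqref{eqn:Jlower} is at least some $c(\eps)>0$ for these $x$. Hence $R\le2J(0)/c(\eps)$. The same argument applies to $\{X_n<-R\}$. It follows that $\theta_*\to\theta_\pm$ in $L^1(0,\pi)$, and $\psi_*\to\Psi_\pm$, as $x\to\pm\infty$.

In particular $-\partial_x\theta_*$ is a non-negative measure which is not zero. Therefore
\[
-V_*=\partial_x\psi_*=G(-\partial_x\theta_*)>0,\qquad \Psi_-<\psi_*<\Psi_+\qquad\text{in }S.
\]
By Lemma~\ref{lem:shear}, $\psi_*$ is negative for $y\le h_+$ and positive for $y\ge h_-$. For each $y\in H$ it has exactly one zero $x=X(y)$, and $X$ is $C^1$ by the implicit function theorem. The strict signs of $\psi_*$ on the lines $y=h_\pm$ force $X(y)\to\pm\infty$ as $y\to h_\pm$. We now have $\theta_*=-\sgn\psi_*$ almost everywhere in $S$. Hence $\theta_*u_*=(-\partial_y|\psi_*|,\partial_x|\psi_*|)$ is divergence free and tangent to the walls, and $\theta_*$ is steady.
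\end{proof}

\section{Energy and orbital stability}\label{sec:orbital}

In this section $\theta_*$ is either a regular bore from Section~\ref{sec:existence} or the extreme bore. In the latter case $H=(0,\pi)$ and $X=0$. The function $\psi_*=G(\sgn x)$ is then odd and strictly increasing in $x$, so again $\theta_*=-\sgn\psi_*$. Thus in both cases $\psi_*\sigma\ge0$ for all $\theta\in\A$. The energy of the perturbation is
\begin{equation}\label{eqn:E}
E(\theta)=\int\psi_*\sigma-\frac12\iint G\,\sigma\sigma'\le d(\theta).
\end{equation}

\subsection{A formula for the energy}
We order the points of $S$ using the translates of the interface, together with the horizontal lines outside $\R\times H$. If $y,y'\in H$, we write $z\prec z'$ when $x-X(y)<x'-X(y')$. Otherwise we write $z\prec z'$ when $y<y'$. This order is invariant under horizontal translations. For the extreme bore it is simply $x<x'$. The function
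\begin{equation}\label{eqn:I}
I(z,z')=\big(1-\theta(z)\big)\big(1+\theta(z')\big)\mathbf 1_{z\prec z'}\ge0
\end{equation}
counts the pairs of points at which the two fluids are in the wrong order. Let $\theta^z$ be the function equal to $1$ at the points preceding $z$ and to $-1$ elsewhere.

\begin{lem}\label{lem:inversion}
Let $k$ be a symmetric kernel, and let $k_*(z)=\int k(z,z')(\theta^z-\theta_*)(z')\,dz'$. Then
\begin{equation}\label{eqn:inversion}
\iint kI=\int k_*\sigma-\frac12\iint k\,\sigma\sigma',
\end{equation}
provided that the integrals on the right converge absolutely. If $d(\theta)<\infty$, then $\iint G|\sigma||\sigma'|\le4d(\theta)$ and
\begin{equation}\label{eqn:Epositive}
E(\theta)=\iint GI+\int_{y\notin H}|f||\sigma|.
\end{equation}
\end{lem}
\begin{proof}
Let $\Omega_0=\{\theta_*=1\}$ and $\Omega_1=\{\theta_*=-1\}$. Then $1-\theta=2\mathbf 1_{\Omega_1}-\sigma$ and $1+\theta=2\mathbf 1_{\Omega_0}+\sigma$. No point of $\Omega_1$ precedes a point of $\Omega_0$, and so
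\[
I=\big(2\mathbf 1_{\Omega_1}(z)\sigma(z')-2\sigma(z)\mathbf 1_{\Omega_0}(z')-\sigma\sigma'\big)\mathbf 1_{z\prec z'}.
\]
Integrating against $k$ and using symmetry gives \eqref{eqn:inversion}.

Now take $k=G$. Then $k_*(z)$ equals $\psi_*(z)$ minus the value at $z$ of the stream function of $\theta^z$. If $y\in H$, then $\theta^z$ is the translate of the bore whose interface passes through $z$, and this value is $0$. Otherwise it is $f(y)$, by \eqref{eqn:flat}. Since $f\sigma\ge0$ for $y\notin H$, we obtain \eqref{eqn:Epositive} whenever $\sigma$ has bounded support.

In particular $E\ge0$ for such perturbations. Apply this to the restrictions of $\sigma$ to bounded subsets of $\Omega_0$ and of $\Omega_1$. Since $G$ is positive definite, it follows that $\iint G|\sigma||\sigma'|\le4d(\theta)$. Also $0\le k_*\sigma\le\psi_*\sigma$. So the integrals converge absolutely whenever $d(\theta)<\infty$, and \eqref{eqn:Epositive} holds in general.
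\end{proof}

The next lemma is proved in Appendix~\ref{sec:conservation}.

\begin{lem}\label{lem:conservation}
Let $\theta$ be a solution with $d(\theta(0))<\infty$. For the extreme bore assume also that $\sigma(0)\in L^1$. Then $d(\theta(t))$ is locally bounded in $t$, and $E(\theta(t))$ is constant. For the extreme bore, $\|\sigma(t)\|_{L^1}$ is locally bounded as well.
\end{lem}

\subsection{Compactness}
If $I=0$ almost everywhere, then almost no point of $\{\theta<1\}$ precedes a point of $\{\theta>-1\}$. These two sets cover $S$, and hence
\begin{equation}\label{eqn:Izero}
I=0\quad\Longrightarrow\quad\theta=\theta_*(\cdot-\xi)\text{ in }\R\times H\text{ for some }\xi\in[-\infty,\infty].
\end{equation}
Here the values $\xi=\mp\infty$ stand for the shears $\theta_\pm$.

\begin{prop}\label{prop:compact}
For each $\mu>0$ there exists $\delta>0$ with the following property. If $\theta\in\A$ satisfies $d(\theta)<\infty$ and $E(\theta)\le\delta$, then $\inf_\xi\|\theta-\theta_*(\cdot-\xi)\|_{\ul}<\mu$.
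\end{prop}
\begin{proof}
Let $d(\theta_n)<\infty$ and $E(\theta_n)\to0$. The right-hand side of \eqref{eqn:Epositive} is invariant under translations of $\theta$, and its restrictions to bounded sets are weak-$*$ continuous. By \eqref{eqn:Izero}, any weak-$*$ limit of translates of the $\theta_n$ is therefore a translate of $\theta_*$ or one of $\theta_\pm$. The convergence then holds in $L^1_\loc$.

Define the $C^1$ functions
\[
m_n(x_0)=\int e^{-|x-x_0|}\theta_n\,dz,
\]
and define $m_*$ and the constants $m_\pm$ in the same way from $\theta_*$ and $\theta_\pm$. We have $m_*'<0$, and $m_*$ decreases from $m_-$ to $m_+$. Since $d(\theta_n)<\infty$, and the limits of $\psi_*$ at $\pm\infty$ vanish only on null sets, we also have $m_n(x_0)\to m_\pm$ as $x_0\to\pm\infty$.

Fix $m\in(m_+,m_-)$. If $m_n(x_n)=m$, then $\theta_n(\cdot+x_n)$ converges to the one translate of $\theta_*$ compatible with this value, and so $m_n'(x_n)<0$ for large $n$. Hence for large $n$ the equation $m_n=m$ has exactly one root.

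Translate $\theta_n$ so that $m_n(0)=m_*(0)$. Then $\theta_n\to\theta_*$ in $L^1_\loc$, and for each $m\in(m_+,m_-)$ the root of $m_n=m$ stays bounded. If $x_n\to\pm\infty$, it follows that $m_n(x_n)\to m_\pm$, and therefore $\theta_n(\cdot+x_n)\to\theta_\pm$ in $L^1_\loc$. Thus $(\theta_n-\theta_*)(\cdot+x_n)\to0$ in $L^1_\loc$ for every sequence $x_n$. This says that $\|\theta_n-\theta_*\|_{\ul}\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bores}(ii)]
By Lemma~\ref{lem:conservation} and \eqref{eqn:E}, we have $E(\theta(t))\le d(\theta(0))$ for all $t$. Proposition~\ref{prop:compact} then bounds the vorticity, and Lemma~\ref{lem:kernel} bounds the velocity.
\end{proof}

\begin{rk}\label{rk:local}
For the extreme bore, $E=\iint GI$ is translation invariant, so $E(\theta)\le C\|\theta-\theta_*(\cdot-\xi)\|_{L^1}$ for every $\xi$. It is conserved, and it vanishes only on translates of $\theta_*$. This is why the convergence of the vorticity in Theorem~\ref{thm:main} has to be local.
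\end{rk}

\section{A Lyapunov functional for the extreme bore}\label{sec:lyapunov}

In this section and the next, $\Psi_0=0$ and $\theta_*=-\sgn x$. We fix
\[
r=10^{-3},
\]
and all constants are absolute.

Let $W=-V_*=\partial_x\psi_*$. Since $\psi_*=G(\sgn x)$, we have $W(z)=2\int_0^\pi G(x,y,y')\,dy'>0$. Consequently
\begin{equation}\label{eqn:Wdual}
\int W\tau=2\int_0^\pi(G\tau)(0,y)\,dy\qquad\text{for }\tau\in L^\infty(S).
\end{equation}
Summing the series \eqref{eqn:G}, we find for $x>0$ that
\begin{equation}\label{eqn:Wx}
W_x=-\frac2\pi\arctan\frac{\sin y}{\sinh x},\qquad
\partial_y^2\psi_*=-1-W_x=-\frac2\pi\arctan\frac{\sinh x}{\sin y}.
\end{equation}
It follows that
\begin{equation}\label{eqn:Wbounds}
ce^{-x}\sin y\le W\le Ce^{-x}\sin y,\qquad\partial_y^2\psi_*\le-c\qquad\text{for }x\ge r.
\end{equation}
The function $\psi_*$ is odd in $x$ and symmetric about $y=\pi/2$.

Let $\zeta(x)$ be the continuous even function which is $1$ on $[0,r]$, affine on $[r,2r]$, and $0$ on $[2r,\infty)$. Define
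\begin{equation}\label{eqn:lambda}
\lambda(x)=-\frac2\pi\int_0^x\zeta'(x')\,\psi_*(x',\pi/2)\,dx'.
\end{equation}
This function is odd and Lipschitz. It vanishes on $[0,r]$, is positive for $x>r$, and is constant for $x\ge2r$.

For the rest of the section, $\theta$ is a solution with $\theta(0)-\theta_*\in L^1$ such that
\begin{equation}\label{eqn:close}
\text{for each $t\ge0$ there exists $\xi_0(t)$ with }\|\theta(t)-\theta_*(\cdot-\xi_0(t))\|_{\ul}\le\mu.
\end{equation}
We assume that $\mu\le\mu_0$, where $\mu_0$ is a sufficiently small absolute constant, and write $\eta=\mu^{1/4}$.

\subsection{Modulation}

\begin{lem}\label{lem:modulation}
There is a $C^1$ function $\xi(t)$ with $|\xi-\xi_0|\le C\mu$ such that
\begin{equation}\label{eqn:orth}
F(\xi(t),t)=0,\qquad\text{where }F(\xi,t)=\int\zeta(x-\xi)\,y\,\theta(t).
\end{equation}
\end{lem}
\begin{proof}
By \eqref{eqn:weak} and weak-$*$ continuity, $F$ is $C^1$. By \eqref{eqn:close},
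\[
F(\xi,t)=-\pi^2\int_0^{\xi-\xi_0(t)}\zeta\,dx+O(\mu),\qquad \partial_\xi F(\xi,t)=-\pi^2\zeta(\xi-\xi_0(t))+O(\mu),
\]
uniformly in $\xi\in\R$. The first formula shows that $F(\cdot,t)$ has roots, all within $C\mu$ of $\xi_0(t)$. The second shows that there is only one, and that the implicit function theorem applies to it.
\end{proof}

From now until the end of the section we use the coordinate $x-\xi(t)$, without changing notation. Then $\|\sigma(t)\|_{\ul}\le C\mu$, and \eqref{eqn:weak} and \eqref{eqn:weak2} hold with $u$ replaced by
\[
v=(U-\dot\xi,V).
\]
Since $U_*=0$ on $x=0$, the divergence theorem on each half of the channel gives
\begin{equation}\label{eqn:split}
\int\theta\,v\cdot\nabla a=\int\sigma\,v\cdot\nabla a-2\int_0^\pi\big(a\,(\phi_y+\dot\xi)\big)(0,y)\,dy.
\end{equation}
We split $\phi=\phi_c+\phi_o$ into a core part $\phi_c=G(\zeta\sigma)$ and an outer part $\phi_o=G((1-\zeta)\sigma)$. By Lemma~\ref{lem:kernel} and the boundary conditions,
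\begin{equation}\label{eqn:phismall}
|\nabla\phi|+|\nabla\phi_c|\le C\eta,\qquad|\phi_c|\le C\eta\sin y.
\end{equation}
The quantity which will be dissipated is
\[
\D(t)=\int w|\sigma|,\qquad w=e^{-|x|}\sin y\,\mathbf 1_{|x|>r}+y\,\mathbf 1_{r<|x|<2r}.
\]
Clearly $\D\le C\mu$. Since $\D$ does not see the strip $|x|<r$, every error term must contain a factor of $\sigma$ from outside this strip, with the correct weight at the walls. This is the point of the next lemma.

\begin{lem}\label{lem:quadratic}
We have
\[
\Big|\int\zeta\phi_x\sigma\Big|+\Big|\int\lambda\phi_x\sigma\Big|+\Big|\int\zeta\sigma\,u\cdot\nabla\phi_o\Big|\le C\eta\D.
\]
\end{lem}
\begin{proof}
Let $\mathcal P$ be the set of pairs $(z,z')$ such that $|x'|>r$, and such that $x,x'$ are neither both greater than $2r$ nor both less than $-2r$. On $\mathcal P$ we have $|s|\ge|x|+|x'|-4r$. Integrating first in $z$ and using \eqref{eqn:small}, we obtain
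\begin{equation}\label{eqn:P}
\iint_{\mathcal P}K\sin y'\,|\sigma||\sigma'|\le C\eta\D.
\end{equation}

The kernel $\partial_xG$ is antisymmetric. So the first two integrals, and the term $\int\zeta\sigma U\partial_x\phi_o$ in the third, have the form $\frac12\iint n\,\partial_xG\,\sigma\sigma'$, where $n$ is respectively
\[
\zeta(x)-\zeta(x'),\qquad\lambda(x)-\lambda(x'),\qquad(\zeta U)(z)(1-\zeta(x'))-(\zeta U)(z')(1-\zeta(x)).
\]
In each case $|n|\le C\hat\rho^{1/2}$, and $n$ vanishes unless $(z,z')\in\mathcal P$ or $(z',z)\in\mathcal P$. The function $|n\,\partial_xG|$ is symmetric, so it suffices to integrate over $\mathcal P$. There \eqref{eqn:kernel} and \eqref{eqn:P} apply.

The remaining term $\int\zeta\sigma V\partial_y\phi_o$ has the kernel $\zeta(x)(1-\zeta(x'))V(z)\partial_yG$, which vanishes outside $\mathcal P$. Since $V$ is H\"older continuous and vanishes on the walls, $|V|\le C(\sin y)^{1/2}$. So \eqref{eqn:kernel} and \eqref{eqn:P} apply again.
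\end{proof}

\begin{lem}\label{lem:xidot}
We have $|\dot\xi|\le C\D$.
\end{lem}
\begin{proof}
Differentiate \eqref{eqn:orth}, and use \eqref{eqn:split} with $a=\zeta y$. Since $V=-W+\phi_x$, this gives
\[
0=\int\sigma\big(\zeta'y(U-\dot\xi)+\zeta(\phi_x-W)\big)-2\int_0^\pi y\,\phi_y(0,y)\,dy-\pi^2\dot\xi.
\]
Integrating by parts and using \eqref{eqn:Wdual}, we see that $-2\int_0^\pi y\phi_y(0,y)\,dy=\int W\sigma$. Hence
\[
\Big(\pi^2+\int\zeta'y\sigma\Big)\dot\xi=\int(1-\zeta)W\sigma+\int\zeta'yU\sigma+\int\zeta\phi_x\sigma.
\]
The coefficient of $\dot\xi$ is $\pi^2+O(\mu)$. The right-hand side is $O(\D)$, by \eqref{eqn:Wbounds} and Lemma~\ref{lem:quadratic}.
\end{proof}

In particular,
\begin{equation}\label{eqn:vclose}
|v-u_*|\le C\eta.
\end{equation}

\subsection{Monotonicity}
Define the core energy and the outer impulse by
\[
E_c=\int\zeta\psi_*\sigma-\frac12\int\zeta\sigma\phi_c,\qquad N=\int\lambda y\sigma\ge0.
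\]

\begin{lem}\label{lem:flux}
We have
\begin{equation}\label{eqn:flux}
\frac d{dt}(E_c+N)=-\int b|\sigma|+O(\eta\D),
\end{equation}
where $b$ is even in $x$ and satisfies
\begin{equation}\label{eqn:blower}
b\ge c\,y\,(y-\pi/2)^2\,\mathbf 1_{r<|x|<2r}+c\,|\lambda(x)|\,e^{-|x|}\sin y.
\end{equation}
\end{lem}
\begin{proof}
Let $\psi_c=\psi_*-\phi_c=\psi+\phi_o$. By \eqref{eqn:weak} and \eqref{eqn:weak2}, we have $\dot E_c=\int\theta\,v\cdot\nabla(\zeta\psi_c)$. Now $u\cdot\nabla\psi_c=u\cdot\nabla\phi_o$, and $\psi_c=-\phi_c$ on $x=0$. So \eqref{eqn:split} gives
\[
\dot E_c=\int\zeta'(U-\dot\xi)\psi_c\sigma+\int\zeta\sigma\,u\cdot\nabla\phi_o-\dot\xi\int\zeta\sigma\,\partial_x\psi_c+2\int_0^\pi\big(\phi_c(\phi_y+\dot\xi)\big)(0,y)\,dy.
\]
By antisymmetry $\int\zeta\sigma\,\partial_x\phi_c=0$, and so \eqref{eqn:Wdual} shows that $\int\zeta\sigma\,\partial_x\psi_c=2\int_0^\pi\phi_c(0,y)\,dy$. Thus $\dot\xi$ cancels between the last two terms. Since $\phi_c\partial_y\phi_c$ integrates to zero in $y$, what remains of them is
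\[
-2\int_0^\pi(\phi_o\,\partial_y\phi_c)(0,y)\,dy.
\]
By \eqref{eqn:phismall} and \eqref{eqn:Wdual}, this is at most $C\eta\int(1-\zeta)W|\sigma|\le C\eta\D$ in absolute value. The second term of $\dot E_c$ is covered by Lemma~\ref{lem:quadratic}. In the first term, $(U-\dot\xi)\psi_c=U_*\psi_*+O(\eta\sin y)$. Therefore
\[
\dot E_c=\int\zeta'U_*\psi_*\sigma+O(\eta\D).
\]

For $N$ we use \eqref{eqn:split} with $a=\lambda y$, which vanishes on $x=0$. This is justified by a cut-off at large $|x|$, since $\|\sigma\|_{L^1}$ is locally bounded in time. By \eqref{eqn:vclose} and Lemma~\ref{lem:quadratic},
\[
\dot N=\int\big(\lambda'y(U-\dot\xi)+\lambda(\phi_x-W)\big)\sigma=\int(\lambda'yU_*-\lambda W)\sigma+O(\eta\D).
\]
The coefficients of $\sigma$ in the two leading terms are odd in $x$, and $\sigma$ has the sign of $x$. Recalling \eqref{eqn:lambda}, we obtain \eqref{eqn:flux} with
\[
b=|\zeta'|\,y\,U_*\Big(\frac{\psi_*(x,y)}y-\frac{\psi_*(x,\pi/2)}{\pi/2}\Big)+\lambda W\qquad\text{for }x>0.
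\]
Both $U_*$ and the expression in brackets vanish at $y=\pi/2$. For $x\ge r$ their $y$ derivatives are at most $-c$, by \eqref{eqn:Wbounds} and the identity
\[
\partial_y\Big(\frac{\psi_*}y\Big)=\frac1{y^2}\int_0^yy'\,\partial_y^2\psi_*(x,y')\,dy'.
\]
Their product is therefore at least $c(y-\pi/2)^2$, and \eqref{eqn:blower} follows.
\end{proof}

The bound \eqref{eqn:blower} shows that $b$ controls $w$, except near the two points $(\pm r,\pi/2)$. At these points a streamline is tangent to the edge of the strip $|x|<r$. We repair this with a small correction.

\begin{lem}\label{lem:corrector}
There exist a compactly supported Lipschitz function $a$ and a neighbourhood $\mathcal O$ of the points $(\pm r,\pi/2)$, both independent of $\theta$, such that
\[
\frac d{dt}\int a\sigma\le-c\int_{\mathcal O}|\sigma|+C\int b|\sigma|.
\]
\end{lem}
\begin{proof}
Let $m=\psi_*(r,\pi/2)>0$ and
\[
\ell_\pm=\psi_*-\frac m2\pm\frac m{2\pi}\Big(y-\frac\pi2\Big).
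\]
Let $\chi(x)\ge0$ be Lipschitz, equal to $1$ on $[0,2r]$ and to $0$ on $[3r,\infty)$. For $x>0$ put
\[
a=\chi\,\big(\max(\ell_+,0)-\max(\ell_-,0)\big),
\]
and extend $a$ to be odd in $x$. For $0\le x\le3r$, the sets $\{\ell_\pm>0\}$ lie in
\[
\mathcal K=\{0\le x\le3r,\ \psi_*\ge m/4\}.
\]
This is a compact subset of $\{x>0,\ 0<y<\pi\}$, so $W\ge c$ on $\mathcal K$, and the boundary term in \eqref{eqn:split} vanishes.

By \eqref{eqn:vclose}, $v\cdot\nabla\ell_\pm=\mp mW/2\pi+O(\eta)$. For small $\eta$, we deduce that almost everywhere in $\{x>0\}$,
\[
v\cdot\nabla a\le-c\chi\,(\mathbf 1_{\ell_+>0}+\mathbf 1_{\ell_->0})+C\,\mathbf 1_{\mathcal K\cap\{x\ge2r\}}.
\]
At $(r,\pi/2)$ we have $\ell_\pm=m/2$ and $\chi=1$. On $\mathcal K\cap\{x\ge2r\}$ we have $b\ge c$. Multiply by $\sigma\ge0$ and integrate. The half $x<0$ is treated in the same way, with the signs of $a$ and $\sigma$ both reversed.
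\end{proof}

\begin{prop}\label{prop:lyapunov}
If $\mu_0$ is small enough, then
\begin{equation}\label{eqn:integrable}
\int_0^\infty\big(\D+|\dot\xi|\big)\,dt\le C\big(\|\sigma(0)\|_{L^1}+\mu\big).
\end{equation}
\end{prop}
\begin{proof}
Let $\mathcal L=E_c+N+\nu\int a\sigma$, where $\nu>0$ is a small absolute constant. Lemmas~\ref{lem:flux} and~\ref{lem:corrector} give
\[
\dot{\mathcal L}\le-\frac12\int b|\sigma|-c\nu\int_{\mathcal O}|\sigma|+C\eta\D.
\]
By \eqref{eqn:blower} we have $b+\mathbf 1_{\mathcal O}\ge cw$. Hence $\dot{\mathcal L}\le-c\D$ once $\eta$ is small enough. Since $N\ge0$, we have $\mathcal L(t)\ge-C\mu$, while $\mathcal L(0)\le C\|\sigma(0)\|_{L^1}$. This bounds $\int_0^\infty\D\,dt$, and Lemma~\ref{lem:xidot} completes the proof.
\end{proof}

\section{Ruling out trapped solutions}\label{sec:rigidity}

We return to fixed coordinates. Proposition~\ref{prop:lyapunov} leaves open the possibility that a perturbation survives for all time within distance $r$ of the interface. We now exclude this. No smallness is needed.

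\begin{prop}\label{prop:rigidity}
Let $\theta$ be a solution defined for all $t\in\R$. Suppose that, for every $t$, $\sigma(t)$ vanishes for $|x|>r$ and $\int y\sigma(t)=0$. Then $\theta\equiv\theta_*$.
\end{prop}
\begin{proof}
We begin with a virial identity. Let
\[
M=\int x\Big(y-\frac\pi2\Big)\sigma,\qquad Z=\Big(y-\frac\pi2\Big)\partial_y-x\partial_x,\qquad q=-(Z+Z')G,
\]
where $Z'$ is $Z$ acting in the variable $z'$. The weight in $M$ vanishes on $x=0$. Cutting it off at large $|x|$, and using \eqref{eqn:split} with $\dot\xi=0$, we find
\[
\dot M=\int\sigma\,Z\psi=\int\sigma\,Z\psi_*+\frac12\iint q\,\sigma\sigma'.
\]
The vector field $Z$ is divergence free and tangent to $x=0$, and $G$ vanishes on the walls. Hence $\int(Z'G)\sgn x'\,dz'=0$, and so $Z\psi_*=-\int q\sgn x'\,dz'$.

Put $\alpha=y-y'$ and $\beta=y+y'-\pi$, both of which lie in $(-\pi,\pi)$. From \eqref{eqn:G} we compute that $q=q_1-q_2$, where
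\[
q_1=\frac1{4\pi}\Big(\frac{\alpha\sin\alpha}{\cosh s-\cos\alpha}+\frac{\beta\sin\beta}{\cosh s+\cos\beta}\Big)\ge0,\qquad q_2=|s\,\partial_sG|.
\]
In particular $q$ is even in $s$, so that $\int q(z,z')\theta^z(z')\,dz'=0$. In the notation of Lemma~\ref{lem:inversion}, this means that $Z\psi_*=-q_*$. That lemma now gives
\begin{equation}\label{eqn:virial}
\dot M=-\iint q_1I+\iint q_2I.
\end{equation}

Next we show that the first term dominates. This is not true pointwise, because $q<0$ for nearly horizontal pairs close to the middle of the channel. We compare each such pair with two steep ones. For $x<x'<x''$ we have the triangle inequality
\begin{equation}\label{eqn:triangle}
I(z,z'')\le I(z,z')+I(z',z'').
\end{equation}
To see this, multiply the left-hand side by $1=\frac12(1+\theta(z'))+\frac12(1-\theta(z'))$ and use $|\theta|\le1$. Note also that $I(z,z')=0$ unless $-r<x<x'<r$.

Let $\tilde I$ be the restriction of $I$ to the pairs with $\pi/8\le|y-y'|\le7\pi/8$. For each $y$, the heights $y'\in(0,\pi)$ which violate this condition form a set of measure $\pi/4$. So, given $y$ and $y''$, the heights $y'$ which satisfy it with both form a set of measure at least $\pi/2$. Averaging \eqref{eqn:triangle} over these heights and over $x'\in(x,x'')$, we get
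\[
I(z,z'')\le\frac2{\pi|x-x''|}\int\big(\tilde I(z,z')+\tilde I(z',z'')\big)\,dz'.
\]
By \eqref{eqn:Wx}, $\int_0^\pi|\partial_sG|\,dy'=\frac12|W_x(s,y)|\le\frac12$. Multiply the previous inequality by $q_2(z,z'')$ and integrate over $|x|,|x''|<r$. This yields
\[
\iint q_2I\le\frac{4r}\pi\iint\tilde I\le\frac1{500}\iint\tilde I.
\]
On the other hand, wherever $\tilde I\ne0$ we have $|s|\le1$, and so
\[
q_1\ge\frac{\sin(\pi/8)}{32(\cosh1+1)}\ge\frac1{250}.
\]
Thus $\iint q_1I\ge2\iint q_2I$, and \eqref{eqn:virial} becomes
\begin{equation}\label{eqn:virial2}
\dot M\le-Q,\qquad Q=\iint q_2I\ge0.
\end{equation}

Consider the set of $\theta\in\A$ with $\sigma=0$ for $|x|>r$ and $\int y\sigma=0$. It is weak-$*$ compact, and $M$ and $Q$ are continuous on it. Since $q_2>0$ almost everywhere, \eqref{eqn:Izero} shows that $Q$ vanishes only at translates of $\theta_*$. The only translate in the set is $\theta_*$ itself. As $M$ is bounded, \eqref{eqn:virial2} gives $\int_\R Q\,dt<\infty$. So there are sequences $t_n^\pm\to\pm\infty$ along which $Q\to0$. Along them $\theta\to\theta_*$ weak-$*$, and hence $M\to0$. Integrating \eqref{eqn:virial2} from $t_n^-$ to $t_n^+$, we conclude that $Q\equiv0$.
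\end{proof}

The proofs of the two convergence theorems can now be completed.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:conservation}, \eqref{eqn:E} and Proposition~\ref{prop:compact}, we can choose $\delta_0$ so that \eqref{eqn:close} holds with $\mu=\mu_0$. Proposition~\ref{prop:lyapunov} shows that $\xi(t)$ has a limit $\xi_\infty$.

Let $t_n\to\infty$, and let $\theta^\infty$ be a corresponding limit solution of $\theta(t,\cdot+\xi_\infty)$. Since $|\sigma|=\sigma\sgn x$, the functional $\D$ is weak-$*$ continuous. By \eqref{eqn:integrable}, it vanishes identically along $\theta^\infty$. Thus $\theta^\infty(t)=\theta_*$ for $|x|>r$ and all $t$. Passing to the limit in \eqref{eqn:orth}, and using $\int\zeta y\theta_*=0$, we also get $\int y(\theta^\infty(t)-\theta_*)=0$. Proposition~\ref{prop:rigidity} gives $\theta^\infty\equiv\theta_*$.

The sequence $t_n$ was arbitrary, so $\theta(t)\to\theta_*(\cdot-\xi_\infty)$ weak-$*$. The limit takes only the values $\pm1$, and (i) follows.

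For (ii), let $0<\mu\le\mu_0$. If $\|\theta(0)-\theta_*\|_{L^1}$ is small enough, and at most $\mu$, then \eqref{eqn:close} holds with $\xi_0(0)=0$. Lemma~\ref{lem:modulation} gives $|\xi(0)|\le C\mu$, so the right-hand side of \eqref{eqn:integrable} is at most $C\mu$. Hence $|\xi(t)|\le C\mu$ and $\|\theta(t)-\theta_*\|_{\ul}\le C\mu$ for all $t$. The bound on the velocity follows from Lemma~\ref{lem:kernel}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:odd}]
By symmetry $U=0$ on $x=0$. Since $U$ is continuous and $\|\sigma(t)\|_{L^1}$ is locally bounded, we may use $y\mathbf 1_{x>0}$ as a weight, by approximation. For $x>0$ we have $\sigma=1+\theta$, and so
\[
N_+=\int_{x>0}y(1+\theta)\qquad\text{satisfies}\qquad\dot N_+=\int_{x>0}V(1+\theta).
\]
As $G1$ is independent of $x$, we can write $V=\partial_xG(1+\theta)$. The pairs with $x,x'>0$ contribute nothing, by antisymmetry. Using the sign of $\partial_xG$ in \eqref{eqn:gradG}, we are left with
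\[
\dot N_+=-\iint_{x'<0<x}|\partial_xG|\,\big(1+\theta(z)\big)\big(1+\theta(z')\big).
\]
The double integral is therefore integrable in time. Its kernel is integrable, so it is weak-$*$ continuous, and it vanishes along every limit solution $\theta^\infty$. Hence at each time $\theta^\infty=-1$ on one of the two halves of the channel, and by oddness $\theta^\infty=\pm\theta_*$. The bound $N_+(t)\le N_+(0)$ passes to the limit and excludes $-\theta_*$. So $\theta(t)\to\theta_*$ weak-$*$, which gives \eqref{eqn:convergence}.
\end{proof}

\appendix
\section{Proof of Lemma~\ref{lem:conservation}}\label{sec:conservation}

Let $\vartheta(x)=\sech(x/R)$ with $R\ge10$, so that $|\vartheta'|+|\vartheta''|\le C\vartheta/R$ and $\vartheta(x)\le e^{|s|/10}\vartheta(x')$. Constants below are independent of $R$. Put
\[
\kappa(z,z')=e^{-|s|/2}\big(1+\log(1/\hat\rho)\big),\qquad B(t)=d(\theta(t))+\iint\kappa|\sigma||\sigma'|.
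\]
Since $\theta_*\nabla(\vartheta\psi_*)=-\nabla(\vartheta|\psi_*|)$, we have
\begin{equation}\label{eqn:null}
\int\theta_*\,u\cdot\nabla(\vartheta\psi_*)=0.
\end{equation}

We first show that $B$ is locally bounded. For the extreme bore, let $\chi(x)=\max(-1,\min(x,1))$. The weight $\vartheta\chi$ vanishes on the interface, and so
\[
\frac d{dt}\int\vartheta\chi\sigma=\int(\vartheta\chi)'U\sigma\le C+C\int\vartheta\chi\sigma.
\]
Gronwall's inequality and the limit $R\to\infty$ bound $\|\sigma(t)\|_{L^1}$, and with it $B$.

For a regular bore, let $\mathcal N=\{h_+/2<y<(h_-+\pi)/2\}$. Outside $\mathcal N$ we have $|\psi_*|\ge c$, because $\Psi_-<\psi_*<\Psi_+$. For pairs in $\mathcal N$ with $|s|\le4$ we have $\kappa\le CG$. Apply Lemma~\ref{lem:inversion} to the restriction of $\sigma$ to $S_j=\{|x-j|\le2\}$, for each integer $j$. It follows that
\[
\Big(\int_{S_j}|\sigma|\Big)^2\le C\iint_{S_j\times S_j}\kappa|\sigma||\sigma'|\le C\int_{S_j}\psi_*\sigma.
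\]
Summing over $j$, and using Young's inequality for distant pairs, we get
\begin{equation}\label{eqn:kappa}
\iint\vartheta(x)\kappa|\sigma||\sigma'|\le Cd_\vartheta,\qquad\text{where }d_\vartheta=\int\vartheta\psi_*\sigma.
\end{equation}
By \eqref{eqn:null} and the identity $u\cdot\nabla\psi_*=u\cdot\nabla\phi$,
\[
\dot d_\vartheta=\int\vartheta'U\psi_*\sigma+\frac12\iint\big((\vartheta u)(z)\cdot\nabla_zG+(\vartheta u)(z')\cdot\nabla_{z'}G\big)\sigma\sigma'.
\]
Pairs with a point outside $\mathcal N$ contribute at most $Cd_\vartheta$, by \eqref{eqn:kernel}. For pairs in $\mathcal N$ we have $|\nabla_zG+\nabla_{z'}G|\le Ce^{-|s|}$. Since $u$ is log-Lipschitz, the kernel is then bounded by $C\vartheta(x)\kappa$. Hence $\dot d_\vartheta\le Cd_\vartheta$, by \eqref{eqn:kappa}. Applying Gronwall's inequality and letting $R\to\infty$, we again find that $B$ is locally bounded.

Now consider either kind of bore, and let $E_\vartheta=\int\vartheta(\psi_*-\frac12\phi)\sigma$. By \eqref{eqn:weak} and \eqref{eqn:weak2},
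\[
\dot E_\vartheta=\int(\sigma+\theta_*)\,u\cdot\nabla(\vartheta\psi+p),\qquad p=\tfrac12\big(\vartheta\phi-G(\vartheta\sigma)\big).
\]
The part containing the factor $\sigma$ is $\int\sigma(\vartheta'U\psi+u\cdot\nabla p)$. We have $|\psi|\le|\psi_*|+G|\sigma|$, and \eqref{eqn:kernel} gives $|\nabla p|\le CR^{-1}\int\kappa|\sigma'|\,dz'$. So this part is $O(B/R)$.

In the part containing $\theta_*$, we may replace $\psi$ by $-\phi$ because of \eqref{eqn:null}. We may then replace $u$ by $u-u_*=(-\phi_y,\phi_x)$, because $\theta_*$ is steady. This leaves
\[
\int\theta_*\,(u-u_*)\cdot(\nabla p-\phi\nabla\vartheta).
\]
The function $p$ vanishes on the walls, and $\Delta p=\vartheta'\phi_x+\frac12\vartheta''\phi$. By the Poincar\'e inequality, the last integral is at most $CR^{-1}\|\nabla\phi\|_{L^2}^2$ in absolute value. Since $\|\nabla\phi\|_{L^2}^2=\iint G\sigma\sigma'$, this is also $O(B/R)$.

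We have shown that $|\dot E_\vartheta|\le CB/R$. As $R\to\infty$ we have $E_\vartheta\to E$ at each time, by dominated convergence. Therefore $E$ is constant.\qed

\end{document}
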